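# Computing Partition Functions Deterministically from Coupling Independence, Without a Degree Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a deterministic fully polynomial time approximation scheme for the partition function of a pairwise spin system with coupling independence. The exponent of the running time depends on neither the maximum degree nor the number of spins. In place of such bounds we assume that the total interaction at each vertex is bounded, and that its neighbors always leave it a constant fraction of its weight. A general result of this kind was known only for bounded degree.

The proof splits the vertices into a constant number of blocks and shows that a recursion for complex marginals contracts inside each block. As applications we obtain schemes, with no degree bound, for pairwise systems with discrete or continuous spins under Dobrushin's condition in its oscillation form, for colorings of triangle-free graphs with $(1.763\ldots+\gamma)\Delta$ colors, and for ferromagnetic Ising models with bounded susceptibility in arbitrary external fields.

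## 1 Introduction

This paper concerns deterministic algorithms for the partition function of a spin system. Each vertex of a graph receives one of $q$ spins, each assignment is weighted by a product of vertex and edge factors, and the task is to compute the total weight. Counting colorings is a special case. So, after discretization, is integrating a function with pairwise interactions.

Exact computation is #P-hard, so one asks for a relative approximation. Markov chain methods provide one in many regimes, in time polynomial in both the number of vertices $n$ and the maximum degree $\Delta$. A broad sufficient condition for their success is *coupling independence* [7]: changing the spin at one vertex changes a bounded number of other spins on average, under a suitable coupling. Chen and Feng [5] derived rapid mixing from this condition on graphs of unbounded degree. It is natural to ask whether the randomness is needed.

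The main deterministic tools are correlation decay [1, 9, 18] and polynomial interpolation [2, 15]. Both enumerate local structures of logarithmic size, which puts $\Delta$ in the exponent. Chen, Feng, Guo, Zhang and Zou [6] proved that coupling independence gives a deterministic fully polynomial time approximation scheme (FPTAS) when $\Delta$ and $q$ are constant. Their exponent is at least polynomial in $\Delta$ and grows with $q$. Shao and Shi [16] derived zero-free regions from coupling independence; to our knowledge these also depend on the degree.

Recently Yin and Zhang [19] removed the degree from the exponent for very weakly interacting systems. Using zero-free regions specific to each model, they extended this to the hard-core and zero-field Ising models in the uniqueness regime, and to colorings with $q\ge(2+\gamma)\Delta$. These works leave open the general question: *does coupling independence give an FPTAS when the degree and the number of spins are unbounded?*

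We show that it does, for pairwise systems with bounded total interaction in which every vertex has room for a spin. The precise statement is Theorem 1.

A related contraction argument appears in the work of Gamarnik and Smedira [11] on the volume of a restricted independent set polytope. They discretize the variables and run the recursion of [9] over the resulting large alphabet. They then restrict the problem to a narrow window next to a trivial case. In that window the normalizing sums are bounded below and the gradient of the recursion has $\ell_1$ norm less than one, uniformly in the size of the alphabet.

Our argument also bounds a gradient in $\ell_1$ norm, but our window is a sparse block of vertices, and the case next to it is the system with that block pinned. Coupling independence makes the gradient inside a block small. Since a constant number of blocks covers the graph, we can repeat the argument until we reach the whole system.

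The recursion must be run with complex weights, and this is the main difficulty. Conditioning on the spin of a vertex produces an average with complex coefficients, which may amplify errors. We replace it by an exact average with the *real* conditional probabilities, and store the discrepancy as a small complex weight on the vertex just conditioned on. These stored weights feed back into the marginals, and the gradient bound closes the loop. The outcome is a zero-free region independent of $\Delta$ and $q$.

Several ingredients are borrowed. The dilution parameter and the algorithm for weak interactions come from [19], and the extrapolation follows [2]. Comparing complex marginals with real ones by induction is the method of [14]. Splitting the vertices into sparse blocks appears in [5], and averaging over layers appears in [6].

Section 2 gives the definitions and the main result. Section 3 constructs the blocks and the states on which the recursion runs. Section 4 proves the contraction, and Section 5 gives the algorithm. Section 6 contains the applications. Section 7 describes what the method does not reach.

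## 2 Definitions and the Main Result

A *spin system* consists of a set $V$ of $n$ vertices, a probability vector $\lambda_v$ on $[q]$ for each vertex, and interactions $A_{uv}(a,c)=A_{vu}(c,a)\in[0,1]$. We take $A_{uv}\equiv1$ if $u=v$ or if $uv$ is not an edge. The partition function is
$$Z=\sum_{\sigma\in[q]^V}H(\sigma)\prod_v\lambda_v(\sigma_v),\qquad H(\sigma)=\prod_{\{u,v\}}A_{uv}(\sigma_u,\sigma_v).$$

We add a spin $0$ that interacts with nothing, so $A_{uv}(0,\cdot)\equiv1$, and write $Q=\{0\}\cup[q]$. The *strength* $J_{uv}=J_{vu}$ is the larger of
$$\max_a\sum_c\lambda_v(c)\bigl(1-A_{uv}(a,c)\bigr)\quad\text{and}\quad\max_c\sum_a\lambda_u(a)\bigl(1-A_{uv}(a,c)\bigr).$$
We write $J(v,S)=\sum_{u\in S}J_{uv}$, and use the same notation for other matrices.

A *boundary condition* for $F\subseteq V$ is an array $\beta=(\beta_{uv})_{u\notin F,\,v\in F}$ with entries in $Q$. It defines the measure
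$$\mu_F^\beta(\sigma)\propto\prod_{v\in F}\Bigl(\lambda_v(\sigma_v)\prod_{u\notin F}A_{uv}(\beta_{uv},\sigma_v)\Bigr)\prod_{\{u,v\}\subseteq F}A_{uv}(\sigma_u,\sigma_v)$$
on $[q]^F$. Let $\mathcal W$ denote the Wasserstein distance for the Hamming metric.

**Definition 1 (Admissible System).** Let $M,\eta\ge1$ and $0<b\le1$. The system is *$(M,b,\eta)$-admissible* if the following hold.

- **(A1) Bounded interaction.** $J(v,V)\le M$ for every $v$.
- **(A2) Room.** For all $u,v\in V$, $a\in Q$ and $\sigma\in Q^V$,
$$\sum_c\lambda_v(c)\,A_{uv}(a,c)\prod_wA_{wv}(\sigma_w,c)\ge b.$$
- **(A3) Coupling independence.** For every $F$, $\beta$ and $v\in F$, and all spins $c,c'$ of positive probability at $v$,
$$\mathcal W\bigl(\mu_F^\beta(\cdot\mid\sigma_v=c),\ \mu_F^\beta(\cdot\mid\sigma_v=c')\bigr)\le\eta.$$

Condition (A1) holds with $M=\Delta$ on any graph. For colorings, $J_{uv}=1/q$ on edges, so we may take $M=1$ and $b=(q-\Delta-1)/q$ when $q\geq\Delta+2$. Condition (A2) allows one neighbor to present two spins at once, so it is somewhat stronger than the permissiveness assumed in [6]. Condition (A3) allows an outside vertex to show different spins to different neighbors. For a class of graphs closed under deleting edges and splitting vertices, this adds nothing to the usual condition under pinnings.

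**Theorem 1 (Approximating the Partition Function).** *Fix $M,b,\eta$. There is a deterministic algorithm which, given an $(M,b,\eta)$-admissible system and $0<\varepsilon<1/2$, produces $\hat Z$ with*
$$1-\varepsilon\le\hat Z/Z\le1+\varepsilon.$$
*It uses $q^{O(1)}(n/\varepsilon)^{O_{M,b,\eta}(1)}$ arithmetic operations and comparisons.*

We next state the technical result behind it. Write $\mathbf e_x$ for the point mass at $x$. For $s\in\mathbb C^V$, define the *diluted* weights and partition function
$$\pi_v^s=(1-s_v)\mathbf e_0+s_v\lambda_v,\qquad Z(s)=\sum_{\sigma\in Q^V}H(\sigma)\prod_v\pi^s_v(\sigma_v).$$
Then $Z(\mathbf 0)=1$ and $Z(\mathbf 1)=Z$.

Given a partition $V=B_1\cup\dots\cup B_k$, a *staircase point* is a vector that, for some $\ell$, equals $1$ on $B_1,\dots,B_{\ell-1}$, a constant $t\in[0,1]$ on $B_\ell$, and $0$ on the later blocks. These points form a path from $\mathbf 0$ to $\mathbf 1$.

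**Theorem 2 (Zero-Free Staircase).** *There are $k$ and $\delta>0$, depending only on $M,b,\eta$, with the following property. For every admissible system one can compute in polynomial time a partition into $k$ blocks such that $Z(s)\ne0$ for all $s\in\mathbb C^V$ within $\ell_\infty$ distance $\delta$ of a staircase point.*

Throughout we use the constants
$$r=e^{-2M/b^2},\qquad C=\frac{18}{rb},\qquad \eta_1=\frac{2\eta}{b},$$
$$R=\lceil60\,C\eta_1^2M^3\rceil,\qquad k=\lceil2(1+MR)^{R+1}\rceil.$$

## 3 Preliminary Technical Results

### 3.1 Bounds on Marginal Probabilities

**Lemma 3 (Changing the Boundary).** *For any boundary conditions $\beta,\beta'$ for $F$,*
$$\mathcal W(\mu_F^\beta,\mu_F^{\beta'})\le\eta_1\sum_{(u,v):\,\beta_{uv}\ne\beta'_{uv}}J_{uv}.$$

*Proof.* Suppose first that they differ in one entry, with $\beta_{uv}=0$ and $\beta'_{uv}=a$. Let $m,m'$ be the two marginals at $v$. By (A2) we have $m\le\lambda_v/b$. Since $m'$ is the normalization of $m(c)A_{uv}(a,c)$, we have $m'(c)\ge m(c)A_{uv}(a,c)$. So the total variation distance between $m$ and $m'$ is at most $J_{uv}/b$.

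Given $\sigma_v$, the two measures agree. Coupling $\sigma_v$ optimally and then applying (A3) gives distance at most $\eta J_{uv}/b$. In general, change one entry at a time, passing through $0$. ∎

**Lemma 4 (Inserting Two Spins).** *Let the vertices outside $F$ be pinned to spins in $Q$, and let some $v\notin F$ be pinned to $0$. Give the vertices of $F$ the weights $\pi^s$, where $s\in[0,1]^V$. Under the resulting Gibbs measure, for all $a,a'\in Q$,*
$$\mathbb E\prod_{w\in F}A_{vw}(a,\sigma_w)A_{vw}(a',\sigma_w)\ge r.$$

*Proof.* Tilt the measure by one factor at a time. When we reach $w$, condition on all other spins. The law of $\sigma_w$ is then proportional to $\pi^s_w(c)\Pi(c)$, where $\Pi\le1$ is the interaction with the vertices other than $v$.

By (A2), the normalizing sum lies in $[b,1]$ both before and after the factor of $w$ is included. Including it lowers the sum by at most $2J_{vw}$. Hence this factor has expectation at least $\max(b,1-2J_{vw}/b)$.

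For $x\ge0$ we have $\max(b,1-x)\ge e^{-x/b}$. Multiplying over $w$ and using (A1) gives the bound. ∎

### 3.2 Weakly Interacting Blocks

Let $\Gamma=(I+RJ)^{R+1}$. This matrix is symmetric and nonnegative, with row sums at most $k/2$.

**Lemma 5 (Partition).** *One can compute in polynomial time a partition $B_1,\dots,B_k$ such that $\Gamma(v,B\setminus\{v\})<1$ for every block $B$ and every $v\in B$.*

*Proof.* If $v$ violates the condition, move it to a block $B'$ with $\Gamma(v,B'\setminus\{v\})\le1/2$. Such a block exists by averaging. The total $\Gamma$-weight of pairs inside blocks drops by at least $1/2$. This weight starts below $nk$, so there are at most $2nk$ moves. ∎

We fix this partition from now on.

**Lemma 6 (Influence Inside a Block).** *Let $B$ be a block, $v\in B$ and $F\subseteq V\setminus B$. Consider two pinnings of $V\setminus F$ that differ only at $v$. The corresponding measures on $[q]^F$ have a coupling $(X,Y)$ with*
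$$J(v,B)+\sum_{w\in F}J(w,B\setminus\{v\})\Pr(X_w\ne Y_w)\le\frac1{12C}.$$

*Proof.* Define
$$D_0=B\setminus\{v\},\qquad D_{i+1}=D_i\cup\{w\in F:J(w,D_i)\ge1/R\}.$$
Then $\mathbf 1_{D_{i+1}}\le(I+RJ)\mathbf 1_{D_i}$. Therefore, for $i\le R$,
$$R\,J(v,D_i)\le\Gamma(v,D_0)<1.\tag{1}$$

By Lemma 3 there is a coupling with at most $\eta_1M$ expected disagreements. For some $1\le i\le R$, at most $\eta_1M/R$ of these lie in $D_{i+1}\setminus D_i$. Put $D=D_i\cap F$. Keep $X$ and $Y$ outside $D$, and resample them on $D$ from an optimal coupling of their conditional laws.

Every $w\in F\setminus D_{i+1}$ has $J(w,D)<1/R$. By Lemma 3 and (1), the expected number of disagreements in $D$ is now at most
$$\eta_1\Bigl(\frac1R+M\cdot\frac{\eta_1M}R+\frac1R\cdot\eta_1M\Bigr)\le\frac{3\eta_1^2M^2}R.$$
Every $w\in F\setminus D$ lies outside $D_1$, so $J(w,D_0)<1/R$. The quantity in the lemma is thus at most
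$$\frac1R+M\cdot\frac{3\eta_1^2M^2}R+\frac{\eta_1M}R\le\frac{5\eta_1^2M^3}R\le\frac1{12C}.\qquad∎$$

### 3.3 Nearly Pinned States

Fix a staircase point $s^*$, with distinguished block $B_\ell$. Write $\pi_u=\pi_u^{s^*}$ and $\nu_u=\mathbf e_0+\lambda_u$, so that $\pi_u\le\nu_u$.

With hard constraints, adding weight to the spin $0$ creates configurations that were impossible before. We first express this operation as a reweighting of the existing configurations. Put
$$N_u(\sigma)=\sum_c\pi_u(c)\prod_vA_{uv}(c,\sigma_v),$$
which lies in $[b,1]$ by (A2). Order $V$ arbitrarily. For $S\subseteq V$, let $\sigma^{S,u}$ be $\sigma$ with the spins of the members of $S$ after $u$ replaced by $0$. For $\zeta\in\mathbb C^V$ define
$$f_\zeta(\sigma)=\sum_{S\subseteq V}\ \prod_{u\in S}\frac{\zeta_u}{N_u(\sigma^{S,u})}.$$
We call the vertices of $S$ *marked*.

**Lemma 7 (Removal as Reweighting).** *Let $\omega_u$ be complex weights on $Q$, with $\omega_u=\pi_u$ whenever $\zeta_u\ne0$. Then*
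$$\sum_\sigma H(\sigma)f_\zeta(\sigma)\prod_u\omega_u(\sigma_u)=\sum_\sigma H(\sigma)\prod_u(\omega_u+\zeta_u\mathbf e_0)(\sigma_u).$$

*Proof.* Fix a nonempty $S$ on which $\zeta$ does not vanish, and let $u$ be its last element. None of the denominators in the term of $S$ depends on $\sigma_u$. Summing $\pi_u(\sigma_u)H(\sigma)$ over $\sigma_u$ gives $N_u(\sigma)$ times the value of $H$ with $\sigma_u=0$. This cancels the denominator of $u$. Repeating through $S$ in decreasing order leaves the term of the right side in which $S$ is the set of vertices contributing $\zeta_u\mathbf e_0$. ∎

Next we let each vertex carry a pair $x_u=(x_u^1,x_u^2)\in Q^2$. Both spins interact with the other vertices, but only the first is seen by $f_\zeta$. For complex weights $\omega_u$ on $Q^2$, set
$$\mathcal Z=\sum_xH(x)\,f_\zeta(x^1)\prod_u\omega_u(x_u),\qquad H(x)=\prod_{\{u,v\}}\prod_{i,j\in\{1,2\}}A_{uv}(x_u^i,x_v^j).$$

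**Definition 2 (State).** A *state* consists of:

- a set $F$ of *free* vertices;
- a pinning $\tau\in Q^{V\setminus F}$ whose internal interactions are all positive;
- complex *parameters* $\zeta_u$ for $u\in V$, and $z_u(c),z'_u(c)$ for $u\notin F$ and $c\in Q$.

Its weights are $\omega_u=\sum_c\pi_u(c)\mathbf e_{(c,0)}$ for $u\in F$, and
$$\omega_u=\mathbf e_{(\tau_u,0)}+\sum_c\nu_u(c)\bigl(z_u(c)\,\mathbf e_{(\tau_u,c)}+z'_u(c)\,\mathbf e_{(c,\tau_u)}\bigr)\qquad\text{for }u\notin F.$$
The *radius* of the state is the largest modulus of a parameter. A vertex $v\notin F$ is *vacant* if $\tau_v=0$ and $z_v=z_v'=0$.

For a vacant $v$ and $x\in Q^2$, let $K_v(x)$ be the factor by which $\mathcal Z$ changes when $\omega_v$ is replaced by $\mathbf e_x$. Let $\bar K_v(x)$ be its value when all parameters are zero. This is well defined, since $\mathcal Z>0$ there by (A2).

Put $\psi_v(a)=\prod_{u\notin F}A_{vu}(a,\tau_u)$. Lemma 4 gives
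$$r\,\psi_v(a)\psi_v(a')\le\bar K_v(a,a')\le\psi_v(a)\psi_v(a').\tag{2}$$
Every pair in the support of a pinned vertex $u$ contains $\tau_u$. Consequently:

> **(∗)** If $\psi_v(a)=0$, then every term of $\mathcal Z$ in which $v$ carries $a$ vanishes, for all values of the parameters.

We call a state *good* if $\mathcal Z\ne0$ and
$$|K_v(x)-\bar K_v(x)|\le\tfrac12\bar K_v(x)\quad\text{for all vacant }v\text{ and all }x\in Q^2.$$

## 4 Proof of the Contraction Property

This section proves the following statement by induction on $j$, and then deduces Theorem 2.

**Proposition 8.** *There are $1\geq\delta_0\ge\dots\ge\delta_k>0$, depending only on $M,b,\eta$, such that for $0\le j\le\ell$ every state with $F\subseteq B_1\cup\dots\cup B_j$ and radius at most $\delta_j$ is good.*

### 4.1 States Without Free Vertices

Put $\alpha=b/(100M)$ and $L=3e^{5M/b}/b$.

**Lemma 9 (Base Case).** *Every state with $F=\emptyset$ and radius at most $\delta_0=\alpha/(40L^2)$ is good.*

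*Proof.* We work first with radius at most $\delta'=\alpha/(4L)$.

**Excitations.** Expand the weights $\omega_u$ and the sum defining $f_\zeta$. In each term, a vertex $u$ either *rests*, meaning that it is unmarked and contributes $\mathbf e_{(\tau_u,0)}$, or has an *excitation* $e$. An excitation specifies an extra spin $g_u\in Q$, the order of the pair formed by $\tau_u$ and $g_u$, and whether $u$ is marked. A marked vertex contributing $\mathbf e_{(\tau_u,0)}$ is counted with $g_u=0$.

Put $\nu(e)=\nu_u(g_u)$. These numbers sum to $8$ at each vertex, and the coefficient $p(e)$ of an excitation satisfies $|p(e)|\le2\delta'\nu(e)$.

Let $y$ be a set of excitations at distinct vertices. Extend $p$ and $\nu$ multiplicatively to such sets, and put $g_u=0$ at resting vertices. Then $\mathcal Z=H(\tau)\sum_yp(y)\,\mathrm{wt}(y)$, where
$$\mathrm{wt}(y)=\prod_{u\ne v}A_{uv}(g_u,\tau_v)\prod_{\{u,v\}}A_{uv}(g_u,g_v)\prod_{u\in S}\frac1{N_u(y)}.$$
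Here $S$ is the marked set, and $N_u(y)$ is $N_u(\sigma^{S,u})$ evaluated at the first spins $\sigma$.

**A norm.** For a function $\phi$ of $y$, write
$$\nabla_{y'}\phi(y)=\sum_{y''\subseteq y'}(-1)^{|y'\setminus y''|}\phi(y\cup y''),\qquad\|\phi\|=\max_y\sum_{y'}\alpha^{|y'|}\nu(y')\,|\nabla_{y'}\phi(y)|.$$
The last sum is over sets $y'$ of excitations at vertices that rest in $y$. Let $\|\phi\|_*$ be the same expression without the term $y'=\emptyset$.

The product rule
$$\nabla_{y'}(\phi\chi)(y)=\sum_{y''\subseteq y'}\nabla_{y''}\phi(y)\,\nabla_{y'\setminus y''}\chi(y\cup y'')$$
gives $\|\phi\chi\|\le\|\phi\|\|\chi\|$. Applying it to $\phi\cdot(1/\phi)=1$, for a function $\phi\ge b$, gives
$$b\,\|1/\phi\|\le1+\|\phi\|_*\|1/\phi\|.\tag{3}$$

Consider a product $P(y)=\prod_vA_{uv}(c,\theta_v)$. Here $\theta_v$ has a fixed value $\theta_v^0$ when $v$ rests, and is determined by the excitation, with a value in $\{0,\theta_v^0,g_v\}$, when $v$ is excited. The $\nu$-weighted sum of the absolute changes in the factor of $v$ is at most
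$$d_v(c)=8\bigl(1-A_{uv}(c,\theta_v^0)\bigr)+4J_{uv}.$$
Since $8\alpha\le1$, we have $A_{uv}(c,\theta^0_v)+\alpha d_v(c)\le1+4\alpha J_{uv}$. Hence
$$\|P\|\le e^{4\alpha M}\le1.05,\qquad\|P\|_*\le1.05\,\alpha\sum_vd_v(c).$$
The function $N_u$ is an average of such products over $c\sim\pi_u$. So $\|N_u\|_*\le1.05\cdot12\alpha M\le b/2$, and (3) gives $\|1/N_u\|\le2/b$. These bounds persist if one vertex is frozen at an arbitrary spin.

**Inserting one vertex.** Let a resting vertex $v$ receive an excitation or, if $\tau_v=0$, an arbitrary pair, marked or not. This multiplies $\mathrm{wt}$ by $\psi\,G(y)$, where $y$ describes the other vertices. The constant $\psi\le1$ is the product of $\psi_v(g)$ over the at most two new spins $g$. The function $G$ is the product of:

- $\prod_uA_{vu}(g,g_u)$ for each new spin $g$;
- $1/N_v$, if $v$ is marked;
- $1+\mathbf 1_{u\in S}\,(N_u-N_u')/N'_u$ for each $u\ne v$, where $N_u'$ is $N_u$ after the insertion.

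We have $\|\mathbf 1_{u\in S}\|\le1$ and $\|N_u-N'_u\|\le1.05\cdot2J_{uv}$. Therefore
$$\|G\|\le1.05^2\cdot\frac2b\cdot\prod_u\Bigl(1+\frac{5J_{uv}}b\Bigr)\le L.$$

**Induction.** Let $\mathrm{wt}(y)>0$, and let $D$ be a set of vertices resting in $y$. Put $\Xi(y,D)=\sum_{y'}p(y')\,\mathrm{wt}(y\cup y')$, summed over sets $y'$ of excitations on $D$. We show two things by induction on $|D|$:

1. $\Xi(y,D)\ne0$.
2. Under the normalized complex measure $\mathbb E_{y,D}$, the event $y'\supseteq y''$ has mass of modulus at most $\alpha^{|y''|}\nu(y'')$.

Since $\phi(y\cup y')=\sum_{y''\subseteq y'}\nabla_{y''}\phi(y)$, the second claim implies $|\mathbb E_{y,D}\,\phi|\le\|\phi\|$.

Both claims are clear for $D=\emptyset$. For $v\in D$,
$$\Xi(y,D)=\Xi(y,D\setminus\{v\})\Bigl(1+\sum_ep(e)\,\psi_e\,\mathbb E_{y,D\setminus\{v\}}G_e\Bigr),$$
where $e$ runs over the excitations of $v$. The sum has modulus at most $16\delta'L\le1/2$, which proves the first claim.

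It also follows that each excitation $e$ of $v$ has mass of modulus at most $4\delta'L\nu(e)=\alpha\nu(e)$. If $\mathrm{wt}(y\cup e)>0$, condition on $e$ and apply the induction hypothesis to $(y\cup e,D\setminus\{v\})$. Otherwise every term containing $e$ vanishes. This proves the second claim.

**Conclusion.** Taking $y=\emptyset$ and $D=V$ gives $\mathcal Z\ne0$. Let $v$ be vacant, and sum separately over $v$ unmarked and marked. This gives
$$|K_v(x)|\le\frac{\psi L(1+\delta')}{1-\delta'L}\le4L\psi,\qquad\text{where }\psi=\bar K_v(x).$$
Thus $|K_v(x)-\bar K_v(x)|\le5L\bar K_v(x)$ at radius $\delta'$. By the Schwarz lemma, the difference is at most $\frac12\bar K_v(x)$ at radius $\delta'/(10L)=\delta_0$. ∎

### 4.2 Bounding the Gradient

**Lemma 10 (Bounded Gradient).** *Let $1\le j\le\ell$ and $F\subseteq B_1\cup\dots\cup B_{j-1}$. Let $v\in B_j$ be vacant, let $\bar K_v(a,0)>0$, and put*
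$$h=K_v(a,0)/\bar K_v(a,0)-1.$$
*When all parameters are zero, the gradient of $h$ in the variables $z_u(c),z_u'(c)$, for $u\in B_j\setminus\{v\}$ and $c\in Q$, has $\ell_1$ norm at most $1/(3C)$.*

*Proof.* At this point $f_\zeta=1$, and the vertices of $F$ have the undiluted weights $\lambda$. Let $(X,Y)$ be the coupling of Lemma 6 for $\tau_v=a$ and $\tau_v=0$, extended to $V$ by the pinned spins. The derivative of $h$ in either $z_u(c)$ or $z'_u(c)$ is
$$\nu_u(c)\,\mathbb E\Bigl[\prod_wA_{uw}(c,X_w)-\prod_wA_{uw}(c,Y_w)\Bigr].$$
This vanishes for $c=0$. In general, the bracket has modulus at most
$$\sum_{w:\,X_w\ne Y_w}\Bigl[\bigl(1-A_{uw}(c,X_w)\bigr)+\bigl(1-A_{uw}(c,Y_w)\bigr)\Bigr].$$
Summing over $c$ and over both families of variables gives at most $4\sum_wJ_{uw}\Pr(X_w\ne Y_w)$, where the sum includes $w=v$. Now sum over $u$ and apply Lemma 6. ∎

### 4.3 Proof of Proposition 8

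The case $j=0$ is Lemma 9. Suppose the proposition holds for $j-1$. Put $B=B_j$ and
$$\rho=\frac{\delta_{j-1}^2}{3C},\qquad\delta_j=\frac{\rho\,\delta_{j-1}}{3C}.$$
Consider the class of states with $F\subseteq B_1\cup\dots\cup B_j$ in which the parameters $z_u,z'_u$ with $u\in B$ have modulus at most $\rho$, and all other parameters have modulus at most $\delta_j$. It contains the states named in the proposition.

We prove by induction on $|F\cap B|$ that every state in this class is good and also satisfies
$$|K_v(a,0)-\bar K_v(a,0)|\le\frac\rho C\,\bar K_v(a,0)\quad\text{for all vacant }v\in B\text{ and all }a\in Q.\tag{4}$$

**The case $F\cap B=\emptyset$.** The state is good by the proposition for $j-1$. If $\bar K_v(a,0)=0$, then (4) follows from (2) and (∗).

Otherwise, the function $h$ of Lemma 10 is holomorphic and bounded by $1/2$ on the polydisc of radius $\delta_{j-1}$, and it vanishes at the origin. By Lemma 10, its linear part in the variables $z_u,z'_u$ of $B$ is at most $\rho/(3C)$. By Cauchy's estimate, its linear part in the other variables is at most $\delta_j/\delta_{j-1}$, and its higher order terms total at most $(\rho/\delta_{j-1})^2$. Each of these three bounds equals $\rho/(3C)$, so (4) holds.

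**The inductive step.** Pick $u\in F\cap B$. Making $u$ vacant gives a state in the class with fewer free vertices in $B$. Let $\mathcal Z_0\ne0$ be its partition function, and let $K=K_u$ and $\bar K=\bar K_u$ be its ratios.

The real marginal of $u$ in the original state is
$$\mu(c)=\frac{\pi_u(c)\bar K(c,0)}{\bar T},\qquad\bar T=\sum_c\pi_u(c)\bar K(c,0).$$
Since $\bar T$ is an expectation of $N_u$, we have $\bar T\ge b$. By (2) and (∗), spins with $\mu(c)=0$ contribute nothing to any sum below. We therefore let $c,c'$ range over the support of $\mu$.

By (4), the sum $T=\sum_c\pi_u(c)K(c,0)$ satisfies $|T/\bar T-1|\le\rho/C$. Hence $\mathcal Z=T\mathcal Z_0\ne0$. Define $\xi_c$ by
$$\frac{\pi_u(c)K(c,0)}T=\mu(c)(1+\xi_c).$$
Then
$$\sum_c\mu(c)\xi_c=0,\qquad|\xi_c|\le\frac{3\rho}C\le\frac12.$$

By (2) and goodness, $K(c,c')\ne0$ and $K(c,0)\neq0$. For these pairs $x$ put $\hat{\mathbf e}_x=\mathbf e_x/K(x)$. Giving $u$ the weight $\hat{\mathbf e}_x$ yields the partition function $\mathcal Z_0$. Define
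$$\Theta_c=(1+\xi_c)\,\hat{\mathbf e}_{(c,0)}+\sum_{c'}\mu(c')\bigl(\xi_{c'}\,\hat{\mathbf e}_{(c',c)}-\xi_c\,\hat{\mathbf e}_{(c,c')}\bigr).$$
These weights have three properties.

*First, each is normalized.* The coefficients of the $\hat{\mathbf e}_x$ in $\Theta_c$ sum to $1$. So giving $u$ the weight $\Theta_c$ yields $\mathcal Z_0$.

*Second, they average to the free weight.* In $\sum_c\mu(c)\Theta_c$ the two double sums cancel when $c$ and $c'$ are exchanged. Thus
$$T\sum_c\mu(c)\,\Theta_c=\sum_c\pi_u(c)\,\mathbf e_{(c,0)}.\tag{5}$$

*Third, each is nearly pinned.* Multiply $\Theta_c$ by $K(c,0)/(1+\xi_c)$. The result is $\mathbf e_{(c,0)}$ plus multiples of $\mathbf e_{(c,c')}$ and $\mathbf e_{(c',c)}$. By goodness, each multiple has modulus at most
$$18\,\frac\rho C\,\mu(c')\,\frac{\bar K(c,0)}{\bar K(c,c')}\le18\,\frac\rho C\cdot\frac{\nu_u(c')\psi_u(c')}b\cdot\frac1{r\,\psi_u(c')}=\rho\,\nu_u(c').$$
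Here we used (2) and the symmetry of $\bar K$. So this weight defines a state in our class, with $\tau_u=c$ and one fewer free vertex in $B$. Denote its ratios by $K_v^c$ and $\bar K^c_v$.

Now let $v$ be vacant in the original state. The partition function is linear in the weight of $u$. By (5) and the normalization,
$$K_v(x)=\sum_c\mu(c)\,K_v^c(x).$$
Conditioning on the spin of $u$ in the real system gives
$$\bar K_v(x)=\sum_c\mu(c)\,\bar K_v^c(x).$$
The two averages have the same nonnegative coefficients. So every bound of the form $|K_v^c-\bar K^c_v|\le\epsilon\bar K_v^c$ passes to $K_v$ with the same $\epsilon$. This gives both goodness and (4). ∎

### 4.4 Proof of Theorem 2

Put $t_0=\delta_k/8$ and $\delta=\delta_k^2/16$. Let $s$ be within $\delta$ of a staircase point $s^*$. If $s^*$ has value $t<t_0$ on $B_\ell$, replace that value by $0$. Let $F=\{u:s^*_u>0\}$.

For $u\notin F$ we have $|s_u|\le\delta_k/4$, and
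$$\pi_u^s=(1-s_u)\Bigl(\mathbf e_0+\frac{s_u}{1-s_u}\lambda_u\Bigr).$$
Up to a nonzero factor, this is a pinned weight with $\tau_u=0$ and $z'_u(c)=s_u/(1-s_u)$ for $c\in[q]$. We set the other parameters of $u$ to zero.

For $u\in F$ we have $|s_u|\ge\delta_k/16$, and
$$\pi_u^s=\frac{s_u}{s_u^*}\,(\pi_u+\zeta_u\mathbf e_0),\qquad\zeta_u=\frac{s_u^*-s_u}{s_u}.$$

All these parameters have modulus at most $\delta_k$. By Lemma 7, $Z(s)$ is a nonzero multiple of $\mathcal Z$ for the resulting state. That state is good by Proposition 8, so $Z(s)\ne0$. ∎

## 5 A Counting Algorithm

We use two known results.

**Theorem 11 (Yin and Zhang [19, Section 2]).** *Suppose a spin system has interactions in $[0,1]$ and satisfies*
$$\sum_u\sum_c\lambda_u(c)\bigl(1-A_{vu}(a,c)\bigr)\le\frac1{100}$$
*for every vertex $v$ and spin $a$. Then its partition function can be approximated deterministically within relative error $\varepsilon$ using $\mathrm{poly}(n,q,1/\varepsilon)$ arithmetic operations and comparisons.*

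**Lemma 12 (Barvinok [2, Lemma 2.2.3]).** *For $0<\varrho<1$ there are $\beta_0>1$ and a polynomial $\phi$ with nonnegative coefficients such that $\phi(0)=0$, $\phi(1)=1$, and*
$$-\varrho\le\operatorname{Re}\phi(z)\le1+2\varrho,\qquad|\operatorname{Im}\phi(z)|\le2\varrho\qquad\text{for }|z|\le\beta_0.$$

Parametrize the staircase by $t\in[0,1]$, giving block $j$ the value $\min(1,\max(0,kt-j+1))$. Let $\varphi$ be a Bernstein polynomial approximation of this map with error at most $\delta/2$. It sends $[0,1]$ into $[0,1]^k$, with $\varphi(0)=\mathbf 0$ and $\varphi(1)=\mathbf 1$.

For small enough $\varrho$, the polynomial $\varphi$ sends the rectangle of Lemma 12 to within $\delta$ of the staircase. Define
$$P(z)=Z\bigl(\varphi(\phi(z))\bigr).$$
Then $P(0)=1$ and $P(1)=Z$, and $P$ has degree at most $C_1n$ for a constant $C_1\geq1$. By Theorem 2, $P$ has no zero with $|z|\le\beta_0$.

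Choose $0<z_1\le1/250$ so that every coordinate of $\varphi(\phi(z))$ lies in $[0,1/(100M)]$ for $z\in[0,z_1]$. By (A1), Theorem 11 applies to the diluted system at all such $z$. All these choices depend only on $M,b,\eta$.

**Algorithm 1 (ApproxZ).** Let $m=\lceil C_2\log(n/\varepsilon)\rceil$, for a large constant $C_2$.

1. Compute the partition of Lemma 5.
2. For $i=0,\dots,2m$, use Theorem 11 to estimate $\log P(z_1i/2m)$ within additive error $z_1^{2m}$.
3. Interpolate these estimates by a polynomial $\sum_{i\le2m}\hat a_iz^i$.
4. Return $\hat Z=\exp(\hat a_1+\dots+\hat a_m)$.

*Proof of Theorem 1.* Factoring $P$ over its roots gives
$$\log P(z)=\sum_{i\ge1}a_iz^i,\qquad|a_i|\le C_1n\beta_0^{-i}.$$
At each node, the truncation of this series at degree $d=2m$ differs from our estimate by at most $3C_1nz_1^{d}$.

In the variable $z/z_1$, the coefficients of the $i$th Lagrange polynomial have absolute sum at most $2^dd^d/(i!\,(d-i)!)$. These bounds total at most $(4e)^d$. Therefore
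$$\sum_{i=1}^m|\hat a_i-a_i|\le z_1^{-m}(4e)^{2m}\cdot3C_1nz_1^{2m}\le3C_1n\,2^{-m}.$$
The omitted terms satisfy $\sum_{i>m}|a_i|\le C_1n\beta_0^{-m}/(\beta_0-1)$. For large $C_2$, the two errors together are at most $\varepsilon/4$.

The algorithm makes $2m+1$ calls to Theorem 11, each with inverse accuracy $O(z_1^{-2m})=(n/\varepsilon)^{O_{M,b,\eta}(1)}$. The logarithms and the exponential can be evaluated to the required precision within the same time bound. ∎

## 6 From Counting to Integrals and Other Models

### 6.1 Dobrushin's Condition and Continuous Spins

For a real function $\Phi$ of two variables, put
$$\operatorname{osc}\Phi=\sup_{a,a',c,c'}|\Phi(a,c)-\Phi(a',c)-\Phi(a,c')+\Phi(a',c')|.$$

**Corollary 13.** *Fix $0<\gamma<1$. Consider the weight*
$$\exp\Bigl(\sum_vh_v(x_v)+\sum_{\{u,v\}}\Phi_{uv}(x_u,x_v)\Bigr),$$
*where $\sum_u\tanh(\operatorname{osc}\Phi_{uv}/4)\le1-\gamma$ for every $v$.*

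1. *Its sum over $[q]^V$ has an FPTAS with running time polynomial in $n$, $q$ and $1/\varepsilon$.*
2. *If the functions are $\Lambda$-Lipschitz and can be evaluated efficiently, its integral over $[0,1]^V$ has an FPTAS with running time polynomial in $n$, $\Lambda$ and $1/\varepsilon$.*

*Proof.* Since $\operatorname{artanh}$ is superadditive, $\sum_u\operatorname{osc}\Phi_{uv}\le\Sigma:=4\operatorname{artanh}(1-\gamma)$. Absorb the one-variable terms $\Phi_{uv}(a,1)$ and $\Phi_{uv}(1,c)$ into the vertex weights and rescale. We may then assume
$$e^{-2\operatorname{osc}\Phi_{uv}}\le A_{uv}\le1.$$
This gives (A1) and (A2) with $M=1+2\Sigma$ and $b=e^{-4\Sigma}$.

For (A3) we use the classical argument [8, 17]. Under any vertex weights, changing $\sigma_w$ moves the conditional law of $\sigma_u$ by at most $\tanh(\operatorname{osc}\Phi_{uw}/4)$ in total variation. Take a stationary distribution of the two optimally coupled Glauber chains. Its disagreement probabilities satisfy $p_v=1$ and
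$$p_u\le\sum_w\tanh(\operatorname{osc}\Phi_{uw}/4)\,p_w\qquad\text{for }u\ne v.$$
Summing gives $\sum_up_u\le1/\gamma$. So $\eta=1/\gamma$, and Theorem 1 proves the first part.

For the second part, discretize as in [11, 12], with $q$ equally spaced points. This does not increase the oscillations, and it changes the logarithm of the integral by $O(n^2\Lambda/q)$. Take $q$ of order $n^2(1+\Lambda)/\varepsilon$. ∎

For pairwise potentials, this extends [12], which takes quasi-polynomial time on bounded degree graphs and needs each edge factor to vary by $1+O(1/\Delta^2)$.

### 6.2 Colorings of Triangle-Free Graphs

Let $\alpha^*=1.763\ldots$ solve $\alpha=e^{1/\alpha}$.

**Corollary 14.** *For every $\gamma>0$ there is $\Delta_0$ with the following property. The number of proper $q$-colorings has an FPTAS on triangle-free graphs of maximum degree $\Delta\ge\Delta_0$ with $q\ge(\alpha^*+\gamma)\Delta$. The exponent depends only on $\gamma$.*

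*Proof.* We may take $M=1$ and $b=1/3$. We verify (A3) by the arguments of [10, 13].

Fix $F$ and a boundary condition. Suppose $u\in F$ has $d$ neighbors in $F$, and let $\mathcal L$ be the list of colors that the boundary allows at $u$. Then $|\mathcal L|\ge q-\Delta+d$, so $d/|\mathcal L|\le\Delta/q$. Let $p$ be the largest probability of a color at $u$. Clearly $p\le1/(q-\Delta)$.

Condition on the colors of all vertices other than $u$ and these $d$ neighbors. The neighbors are pairwise nonadjacent, and their lists $\mathcal L_i$ have size greater than $q-\Delta$. The probability of $c\in\mathcal L$ at $u$ is proportional to
$$\prod_i\bigl(1-\mathbf 1_{c\in\mathcal L_i}/|\mathcal L_i|\bigr)\le1.$$
By the AM–GM inequality, these products sum to at least $|\mathcal L|\exp\bigl(-\frac d{|\mathcal L|}(1+\frac1{q-\Delta})\bigr)$. Hence, for large $\Delta_0$ and some $\gamma'>0$ depending on $\gamma$,
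$$dp\le\frac\Delta q\exp\Bigl(\frac\Delta q\Bigl(1+\frac1{q-\Delta}\Bigr)\Bigr)\le1-\gamma'.$$

Let $E_i$ be the largest Wasserstein distance caused by changing one boundary entry from one color to another, over all $F$ of size at most $i$. Suppose the entry points to $u$. The two marginals at $u$ come from one distribution by excluding one color or the other. So their total variation distance equals the probability of a single color under one of them.

Couple $u$ optimally. If it disagrees, change the $d$ resulting boundary entries one at a time. This gives
$$E_i\le\frac1{q-\Delta}+(1-\gamma')E_{i-1}.$$
Thus $E_i\le1/(\gamma'(q-\Delta))$, and (A3) holds with $\eta=1+2/\gamma'$. ∎

This threshold was reached for constant $\Delta$ in [14]. For growing $\Delta$, the scheme of [19] needs $q\ge(2+\gamma)\Delta$.

### 6.3 Ferromagnetic Ising Models in Arbitrary Fields

**Corollary 15.** *Fix $\kappa_0$ and $\chi$. Consider Ising models with couplings $0\le\kappa_{uv}\le\kappa_0$ whose zero-field correlations satisfy*
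$$\sum_u\langle\sigma_u\sigma_v\rangle\le\chi\quad\text{for every }v.$$
*The partition function has an FPTAS for arbitrary external fields, including fields of mixed signs.*

*Proof.* By Griffiths' inequalities, $\tanh\kappa_{uv}\le\langle\sigma_u\sigma_v\rangle$. So $\sum_u\kappa_{uv}$ is bounded in terms of $\kappa_0$ and $\chi$. Taking $A_{uv}=e^{\kappa_{uv}(\sigma_u\sigma_v-1)}$ gives (A1) and (A2).

Each $\mu_F^\beta$ is a ferromagnetic Ising model on $F$ with some external field. Ding, Song and Sun [4] proved that in such a model the difference between the means of $\sigma_u$ given $\sigma_v=+1$ and given $\sigma_v=-1$ is largest at zero field. By Griffiths' inequalities, this difference is then at most $2\langle\sigma_u\sigma_v\rangle$. The monotone coupling now gives (A3) with $\eta=\chi$. ∎

## 7 Barriers to the Case of Unbounded Interaction

Condition (A1) is used throughout the proof, and it excludes one prominent problem. For matchings at fixed activity, viewed as a spin system on the line graph, $M$ grows with $\Delta$. The quasi-polynomial algorithm of [19] remains the best known there, and we do not obtain an FPTAS. Interactions among three or more vertices are also outside the scope of Theorem 11 and of our proof.

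For colorings of general graphs, Theorem 1 turns any bound on $\eta$ that is uniform in $\Delta$ into an FPTAS, provided $q\geq(1+\gamma)\Delta+1$. The paper [6] obtains coupling independence for $q\ge1.809\Delta$ from the flip dynamics analysis of [3]. We have not rechecked that its constant is uniform in $\Delta$, so we do not claim that range here.

Finally, the exponent in Theorem 1 is very large. The number of blocks is at least exponential in $R$, and the zero-free radius is cubed at each block. It would be interesting to find an exponent polynomial in $M$, $1/b$ and $\eta$.

## References

[1] A. Bandyopadhyay and D. Gamarnik. Counting without sampling: asymptotics of the log-partition function for certain statistical physics models. *Random Structures & Algorithms* 33, 2008.

[2] A. Barvinok. *Combinatorics and Complexity of Partition Functions*. Springer, 2016.

[3] C. Carlson and E. Vigoda. Flip dynamics for sampling colorings: improving $(11/6-\epsilon)$ using a simple metric. SODA 2025.

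[4] J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. *Probability Theory and Related Fields* 186, 2023.

[5] X. Chen and W. Feng. Rapid mixing via coupling independence for spin systems with unbounded degree. Preprint, 2024.

[6] X. Chen, W. Feng, H. Guo, X. Zhang and Z. Zou. Deterministic counting from coupling independence. arXiv:2410.23225.

[7] X. Chen and X. Zhang. A near-linear time sampler for the Ising model with external field. SODA 2023.

[8] R. L. Dobrushin. Prescribing a system of random variables by conditional distributions. *Theory of Probability and Its Applications* 15, 1970.

[9] D. Gamarnik and D. Katz. Correlation decay and deterministic FPTAS for counting colorings of a graph. *Journal of Discrete Algorithms* 12, 2012.

[10] D. Gamarnik, D. Katz and S. Misra. Strong spatial mixing of list coloring of graphs. *Random Structures & Algorithms* 46, 2015.

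[11] D. Gamarnik and D. Smedira. Computing the volume of a restricted independent set polytope deterministically. arXiv preprint, December 2023.

[12] D. Gamarnik and D. Smedira. Integrating high-dimensional functions deterministically. arXiv:2402.08232.

[13] L. A. Goldberg, R. Martin and M. Paterson. Strong spatial mixing with fewer colors for lattice graphs. *SIAM Journal on Computing* 35, 2005.

[14] J. Liu, A. Sinclair and P. Srivastava. A deterministic algorithm for counting colorings with $2\Delta$ colors. FOCS 2019.

[15] V. Patel and G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. *SIAM Journal on Computing* 46, 2017.

[16] S. Shao and K. Shi. Coupling independence implies zero-freeness. arXiv:2610.12456.

[17] B. Simon. *The Statistical Mechanics of Lattice Gases, Volume I*. Princeton University Press, 1993.

[18] D. Weitz. Counting independent sets up to the tree threshold. STOC 2006.

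[19] Y. Yin and X. Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741.
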